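\documentclass[reqno,10pt]{amsart}
\usepackage{amssymb}

\def\Fbar{\overline{\mathbf F}_p}
\def\bfQ{{\mathbf Q}}
\def\bfR{{\mathbf R}}
\def\bfZ{{\mathbf Z}}
\def\bfC{{\mathbf C}}
\def\calO{{\mathcal O}}
\def\oU{{\overline U}}
\def\oS{{\overline S}}
\def\vol{{\rm vol}}
\def\Sym{{\rm Sym}}
\def\Spec{{\rm Spec}}
\def\Pic{{\rm Pic}}
\def\Mov{\overline{\rm Mov}_1}

\newtheorem{theor}[subsubsection]{Theorem}
\newtheorem{prop}[subsubsection]{Proposition}
\newtheorem{lem}[subsubsection]{Lemma}
\newtheorem{cor}[subsubsection]{Corollary}
\theoremstyle{definition}
\newtheorem{defin}[subsubsection]{Definition}
\newtheorem{rem}[subsubsection]{Remark}
\newtheorem{exam}[subsubsection]{Example}

\begin{document}
\title{Complete curves and ample normal bundles over $\Fbar$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider a smooth projective variety over the algebraic closure of a finite field and determine, up to positive multiples, the numerical classes of its smooth curves with ample normal bundle. These curves generate the movable cone, which answers over this field a question of Boucksom, Demailly, P\u aun and Peternell. We also obtain, over this field and up to numerical equivalence, Hartshorne's conjecture that a multiple of such a curve moves. Both results come from a criterion for an open variety to contain a complete curve with ample normal bundle.
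\end{abstract}

\maketitle

\section{Introduction}

Our purpose is to decide when a smooth quasi-projective variety $U$ contains many complete curves. There is a classical obstruction. If $C\subset U$ is a smooth complete curve with ample normal bundle, then a section of a line bundle $L$ is determined by a jet of bounded order along $C$. Hence $H^0(U,L)$ is finite-dimensional for every $L$; one says that $U$ is {\em pseudo-proper}. We will prove that over $\Fbar$ there is no other obstruction: in a pseudo-proper $U$ of dimension at least two, any finite set of geometric points lies on a smooth complete curve with ample normal bundle (Theorem \ref{mainth}).

Applying this to a torus bundle, we will describe the classes of such curves on a smooth projective variety $X$ over $\Fbar$. Namely, a class $\gamma\in N_1(X)_\bfQ$ has a positive multiple represented by a smooth curve with ample normal bundle if and only if
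\begin{equation}\label{poseq}
\begin{split}
&\gamma\cdot D\ge 0\ \text{ for every effective divisor $D$, and}\\
&\gamma\cdot M>0\ \text{ for every non-zero movable class $M\in N^1(X)_\bfR$.}
\end{split}
\end{equation}
In this case the curve can be made to pass through any number of general points (Theorem \ref{classth}).

\subsection{Choice of a surface}
If $U$ is a surface then the theorem is well known. The boundary of a smooth compactification is negative definite, by a theorem of Artin \cite{Ar} it can be contracted projectively, and one takes hyperplane sections of the contraction. In higher dimension we do not try to contract the boundary. Instead we look for a surface in $U$ whose boundary is negative definite.

A natural candidate is a complete intersection of divisors that have nearly the largest possible poles at infinity. The boundary of such a surface has small total degree. However, it acquires more and more components as the approximation improves, and a single component of tiny degree could destroy negativity. So an estimate on average is not enough. Our key lemma gives the required inequality for all boundary divisors on all blow ups at once. It holds over any algebraically closed field.

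\subsection{Overview of the paper}
In \S\ref{prelimsec} we collect facts about divisors, bound the poles of sections on a pseudo-proper variety, and state the key lemma, Lemma \ref{keylem}. Assuming it, we construct surfaces and complete curves in \S\ref{opensec}, and we treat numerical classes in \S\ref{projsec}. The key lemma is proved in \S\ref{keysec}, which depends only on \S\ref{prelimsec}. Some examples and the limits of the method are the subject of \S\ref{examsec}.

\subsection{Related existence problems}
Boucksom, Demailly, P\u aun and Peternell proved that the movable cone $\Mov(X)$ of a complex projective manifold is dual to the pseudo-effective cone, and asked whether it is generated by curves with ample normal bundle \cite[after Cor. 2.5]{BDPP}. Wu \cite{Wu} recently showed that this is so if singular curves are allowed. For smooth curves he proved it for Mori dream spaces and several other classes of varieties, and left the general case as a question. Over $\bfC$, the classes satisfying (\ref{poseq}) were identified by Lehmann and Xiao \cite{LX} with positive intersection products of big classes. Such products are limits of classes of curves. The results of Ben Yaacov and Hrushovski \cite{BH} are also approximation statements. Approximation does not produce curves disjoint from a given divisor.

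Hartshorne conjectured that some multiple of a smooth subvariety with ample normal bundle moves in a large family \cite[III.4.4]{H2}. Fulton and Lazarsfeld \cite{FL} disproved this for surfaces, and the case of curves is open. Ottem \cite{Ot} showed that the class of such a curve is big (see \cite{Fu} for arbitrary characteristic), and that it is interior to the movable cone if the curve meets every divisor. Bigness implies that a multiple is numerically equivalent to a moving curve plus an effective remainder. The necessity of (\ref{poseq}) is essentially Ottem's argument; what is new here is the sufficiency.

If $U$ is fibered over a complete curve, then horizontal complete curves in $U$ are algebraic points that are integral at every place. With one place left out, such points are provided by the local-global principle of Rumely and Moret-Bailly \cite{MB}. Using all places is the subject of Fekete--Szeg\H o theorems, for which we refer to \cite{Ru} in relative dimension one. Our theorem can be viewed as a geometric statement of this type.

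\subsection{Applications}
Over $\Fbar$ we answer the question of \cite{BDPP} and \cite{Wu} for smooth curves on all smooth projective varieties. In fact every rational ray in the interior of $\Mov(X)$ contains such a curve, and we determine the boundary rays that do. We also remove the effective remainder from Ottem's form of Hartshorne's conjecture: a multiple of the curve is numerically equivalent to a smooth irreducible curve that moves through any given number of general points. See Corollary \ref{maincor}.

We stress what is not proved. The question of \cite{BDPP} and \cite{Wu} was asked over $\bfC$, and we do not settle it there. Nor do we prove Hartshorne's conjecture itself, since our families are not shown to contain a multiple of the given curve as a member.

\subsection{Conventions}
The ground field $k$ is algebraically closed, and it is arbitrary unless we write $k=\Fbar$. Varieties, including curves and surfaces, are integral. By $K$ we denote an algebraically closed extension of $k$. For a projective variety $X$ we identify the numerical classes on $X$ and on $X_K$. The cone $\Mov(X)\subset N_1(X)_\bfR$ is the closed convex cone generated by the general members of covering families of irreducible curves.

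\section{Divisors at infinity}\label{prelimsec}

\subsection{Some facts about divisors}

\subsubsection{The Hodge index theorem}\label{hodgesec}
Let $Y$ be a projective variety of dimension $n\ge 2$ and let $\Omega$ be a product of $n-2$ nef classes. The form $(D,D')\mapsto DD'\Omega$ on $N^1(Y)_\bfR$ has at most one positive eigenvalue. Thus, if $B^2\Omega>0$ then the form is negative semidefinite on $B^\perp$, and $D^2\Omega\le(DB\Omega)^2/B^2\Omega$ for all $D$.

\subsubsection{Volumes}\label{volsec}
If $N_1,N_2$ are nef $\bfQ$-divisors on $Y$ then Siu's inequality states that $\vol(N_1-N_2)\ge N_1^n-nN_1^{n-1}N_2$. The proof in \cite[2.2.15]{La} works in any characteristic.

Let $Y$ be normal and let $D$ be a big $\bfQ$-Cartier divisor. For a sufficiently divisible $m$ let $M_m$ be the moving part of $|mD|$ on the normalized blow up of the base ideal. Fujita's approximation theorem gives $\vol(D)=\sup_m M_m^n/m^n$; see \cite[\S11.4]{La}, and \cite{Ta} for positive characteristic.

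\subsubsection{Divisorial Zariski decomposition}\label{zarsec}
Let $Y$ be smooth. To a pseudo-effective $\bfR$-divisor $D$ and a prime divisor $G$, Nakayama \cite{Na} attaches an asymptotic multiplicity $\sigma_G(D)\ge 0$, and he sets $N_\sigma(D)=\sum_G\sigma_G(D)G$. A class is {\em movable} if it is pseudo-effective and $N_\sigma$ vanishes on it. We need the following facts from \cite[Chs. III, V]{Na}. In positive characteristic they are contained in \cite[Th. 1.1 and \S2]{CHMS}.

(Z1) The function $\sigma_G$ depends only on the numerical class and is lower semicontinuous on the pseudo-effective cone. If $D$ is effective then $N_\sigma(D)\le D$.

(Z2) The components of $N_\sigma(D)$ are linearly independent in $N^1(Y)_\bfR$, and the class of $D-N_\sigma(D)$ is movable.

(Z3) If $M$ is movable and $M\not\equiv 0$, then there is an ample divisor $H$ such that $h^0(Y,\lfloor mM\rfloor+H)\to\infty$ as $m\to\infty$.

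\subsubsection{Semiampleness}\label{keelsec}
A numerically trivial line bundle on a projective scheme over $\Fbar$ is torsion \cite[2.16]{Ke}. Keel's theorem \cite[0.2]{Ke} says that a nef line bundle $L$ on a projective scheme over a field of positive characteristic is semiample if and only if its restriction to the exceptional locus is. This locus is the reduced union of the positive-dimensional subvarieties on which $L$ is not big.

\subsection{Pseudo-proper varieties}

\begin{defin}
A quasi-projective variety $U$ is {\em pseudo-proper} if $H^0(U,L)$ is finite-dimensional for every line bundle $L$.
\end{defin}

The name is taken from \cite{BV}. A torsion-free coherent sheaf embeds into a finite direct sum of powers of any given ample line bundle. So it suffices to test these powers, and the finiteness then holds for all torsion-free coherent sheaves. The next lemma is a uniform version of a finiteness theorem of Hartshorne; compare \cite[Ch. III]{H2} and \cite[\S2]{Ot}.

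\begin{lem}\label{jetlem}
Assume that ${\rm char}(k)>0$. Let $C$ be a smooth complete curve with ample normal bundle $N$ in a smooth variety $U$. Then there is a non-decreasing function $\beta\colon\bfZ\to\bfZ$, vanishing on negative integers, such that $h^0(U,L)\le\beta(\deg L|_C)$ for every line bundle $L$.
\end{lem}
\begin{proof}
Filtering by the order of vanishing along $C$ gives
$$h^0(U,L)\le\sum_{j\ge 0}h^0(C,\Sym^j(N^\vee)\otimes L).$$
An ample bundle on a smooth curve is $p$-ample \cite[7.3]{H1}. So there are an iterated Frobenius $\rho\colon C'\to C$ and a point $x\in C'$ such that $\rho^*N$ is a quotient of a sum of copies of $\calO(x)$. Then $\rho^*\Sym^j(N^\vee)$ is a subbundle of $\calO(-jx)^{\oplus r_j}$ for some $r_j$, and we can take $\beta(d)=\sum_jr_j\max(0,d\deg\rho-j+1)$.
\end{proof}

\subsubsection{Notation}\label{notsec}
Let $U$ be a smooth pseudo-proper variety of dimension $n\ge 2$. Fix a normal projective compactification $\oU$ such that $\oU-U$ is the support of an effective Cartier divisor $E$. Fix also an ample Cartier divisor $A$ on $\oU$ and an integer $a\ge 1$ such that $aA-E$ is nef.

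\begin{lem}\label{polelem}
There is an integer $c\ge 1$ with $H^0(U,mA)=H^0(\oU,m(A+cE))$ for all $m\ge 1$.
\end{lem}
\begin{proof}
By \cite{dJ} there is a generically finite surjection $\rho\colon Y\to\oU$ with $Y$ smooth and projective. The variety $U'=\rho^{-1}(U)$ is pseudo-proper, because direct images of line bundles are torsion-free and coherent.

Suppose that no $c$ works. Since $\oU$ is normal, there are non-zero sections $s_j\in H^0(U,m_jA)$ with the following property: the divisor of $\rho^*s_j$ on $Y$ is $m_j(D_j-F_j)$, where $D_j$ and $F_j$ are effective without common components, $F_j$ is supported on $Y-U'$, and the largest coefficient $t_j$ of $F_j$ tends to infinity. Passing to a subsequence, we can assume that $F_j/t_j$ converges to a non-zero effective $\bfR$-divisor $F$.

Since $D_j\equiv\rho^*A+F_j$, the classes of $D_j/t_j$ converge to the class of $F$. A component $G$ of $F$ does not occur in $D_j$ for large $j$, so $\sigma_G(F)=0$ by (Z1). As $N_\sigma(F)\le F$, we see that $F$ is movable. By (Z3), the spaces $H^0(Y,\lfloor mF\rfloor+H)$ have unbounded dimension for some $H$. They all lie in $H^0(U',H)$, which is a contradiction.
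\end{proof}

\subsection{Boundary divisors}

\subsubsection{Models}
A {\em model} is a normal projective variety $Y$ with a birational morphism $Y\to\oU$ that is an isomorphism over $U$. Any two models are dominated by a third. We identify $\bfQ$-Cartier divisors with their pullbacks to higher models, so inequalities and intersection numbers make sense for divisors given on different models. A {\em boundary divisor} is a $\bfQ$-Cartier $\bfQ$-divisor on a model whose support is disjoint from $U$.

\subsubsection{Positive parts}\label{possec}
On a suitable model, any boundary divisor $D$ can be written as $D^+-D^-$, where $D^\pm$ are effective boundary divisors with disjoint supports. Indeed, we can assume that $D$ is Cartier. On the normalized blow up of the fractional ideal $\calO+\calO(D)$, one of $D$ and $-D$ is effective near each point. On every prime divisor of every higher model, the coefficient of $D^+$ is the positive part of the coefficient of $D$. In particular, $D\le D'$ implies $D^+\le D'^+$.

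\subsubsection{The key lemma}
We call a divisor $Q=A+\phi$ {\em admissible} if $\phi$ is an effective boundary divisor and $Q$ is semiample. The following statement will be proved in \S\ref{keysec}.

\begin{lem}\label{keylem}
In the situation of \S\ref{notsec}, there are an admissible divisor $Q$ and a rational number $\delta>0$ such that $P=Q+\delta A$ has the following property. Every effective boundary divisor $F$ with $F^2P^{n-2}\ge 0$ satisfies $FP^{n-1}=0$.
\end{lem}

\section{Complete curves: open varieties}\label{opensec}

\subsection{Construction of surfaces}
We keep the notation of \S\ref{notsec} and fix $P$ as in Lemma \ref{keylem}. The contraction defined by the semiample divisor $P$ contracts only curves on which $A$ is trivial. Hence its target $Y_0$ is a model, and $P$ is ample on $Y_0$. Choose $d$ so that $L=dP$ is a very ample Cartier divisor on $Y_0$.

\begin{prop}\label{boundprop}
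There are a model $Y$ dominating $Y_0$, an effective boundary divisor $F$ on $Y$, and sections $s_1,\dots,s_{n-2}$ of $L$ such that the closed set
$$Z=E\cap\{s_1=\dots=s_{n-2}=0\}\subset Y$$
has dimension at most one and $\Gamma=P+F$ is numerically trivial on $Z$.
\end{prop}
\begin{proof}
Step 1. {\it Choice of the model.} Starting from $Y_0$, we repeatedly blow up the closures of the singular points lying over points of codimension two of $Y_0$, and normalize. By Lipman's resolution of two-dimensional schemes \cite{Li} this process stops. We get a model $Y'$ that is regular over all points of $Y_0$ of codimension at most two.

Consider the components of $Y'-U$ whose images in $Y_0$ have codimension at most two. Let $Y$ be the normalized blow up of the product of their ideals, and let $G_1,\dots,G_r$ be the Cartier divisors that these ideals define on $Y$. There is a closed set $T\subset Y_0$ of codimension at least three such that, over $Y_0-T$, the variety $Y$ is regular and the $G_j$ are precisely the prime components of $Y-U$.

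Step 2. {\it The matrix $(G_iG_jP^{n-2})$ is negative definite.} Let $\Pi=|L|^{n-2}$, let $I\subset Y\times\Pi$ be the incidence variety, and let $S_\eta$ be the generic fiber of $I\to\Pi$. The map $I\to Y$ is a locally trivial bundle whose fibers are products of projective spaces, and $S_\eta$ misses the preimage of $T$. Hence $S_\eta$ is a regular integral projective surface over $k(\Pi)$. The restrictions $Z_j=G_j|_{S_\eta}$ are non-empty because $G_j$ has image of dimension at least $n-2$ in $Y_0$. They are distinct prime divisors, and their union is $E\cap S_\eta$. We have $Z_iZ_j=d^{n-2}G_iG_jP^{n-2}$, so the off-diagonal entries of our matrix are non-negative.

If the matrix is not negative definite, then there is a non-zero rational combination $G=\sum g_jG_j$ with $G^2P^{n-2}\ge 0$. Replacing $g_j$ by $|g_j|$, we can assume that $G$ is effective. Lemma \ref{keylem} gives $GP^{n-1}=0$. Since $P^n>0$, it follows from \S\ref{hodgesec} that $GHP^{n-2}=0$ for every divisor $H$ on $Y$. For an ample $H$ this is impossible, because $G|_{S_\eta}$ is effective and non-zero.

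Step 3. {\it Specialization.} By Step 2 there is a unique rational combination $F=\sum f_jG_j$ with $(P+F)Z_j=0$ for all $j$. Write $F|_{S_\eta}=F'-F''$, where $F'$ and $F''$ are effective without common components. As $FZ_j\le 0$ for all $j$, we have $F''^2\ge F'F''\ge 0$. So $F''=0$ and $F$ is effective.

The generic fiber of the projective morphism $I\cap(E\times\Pi)\to\Pi$ has dimension at most one, and $\Gamma$ is numerically trivial on it. Both properties hold for the fibers over a dense open subset of $\Pi$. Any $k$-point of this subset gives the required sections.
\end{proof}

We will now move the surface while keeping its boundary inside $Z$. Let us record the form of Bertini's theorem that is needed. A space of sections of a line bundle {\em separates schemes of length $q$} if it surjects onto the sections over every subscheme of length at most $q$.

\begin{lem}\label{bertlem}
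Let $W$ be a smooth $K$-variety of dimension at least two, let $\Sigma\subset W(K)$ be finite, and let $\Lambda$ be a finite-dimensional space of sections of a line bundle that separates schemes of length $|\Sigma|+2$. Let $D$ be the zero scheme of a general element of $\Lambda$ vanishing on $\Sigma$.

(i) $D$ is smooth and irreducible.

(ii) Fix in advance a constructible family $B$ of subschemes of length two of $W$. If its members are disjoint from $\Sigma$, then those contained in $D$ form a family of dimension at most $\dim B-2$. If no member is contained in $\Sigma$, then they form a family of dimension at most $\dim B-1$.
\end{lem}
\begin{proof}
A subscheme of length two imposes two conditions on the sections vanishing on $\Sigma$ if it is disjoint from $\Sigma$, and at least one condition if it is not contained in $\Sigma$. This gives (ii) by a dimension count, and also the smoothness of $D$ at $\Sigma$. On $W-\Sigma$ these sections define an injective unramified morphism to a projective space, so the rest of (i) follows from \cite[6.3]{Jo}.
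\end{proof}

\begin{prop}\label{surfprop}
Every finite set $\Sigma\subset U(K)$ lies on a smooth closed surface $S^\circ\subset U_K$ with the following properties.

(i) The normal bundle of $S^\circ$ is $\calO(lL)^{\oplus(n-2)}$ for some $l>0$.

(ii) The closure $S$ of $S^\circ$ in $Y_K$ satisfies $S-S^\circ\subset Z_K$.

(iii) $\Gamma|_S$ is nef and big, and its degree on a curve of $S$ is zero if and only if the curve lies in $S-S^\circ$.
\end{prop}
\begin{proof}
Let $e$ be the canonical section of $\calO(E)$. For large $l$ the sections of $lL-E$ on $(Y_0)_K$ separate schemes of length $|\Sigma|+2$. Choose one after another
$$s'_i=\lambda_is_i^l+et_i,\qquad\lambda_i\in K,\quad t_i\in H^0((Y_0)_K,lL-E),\quad 1\le i\le n-2,$$
where $(\lambda_i,t_i)$ is general subject to the vanishing of $s'_i$ on $\Sigma$. The sections $et_i$ take arbitrary values on $\Sigma$, so $\lambda_i\ne 0$. By Lemma \ref{bertlem}, the $s'_i$ cut out a smooth irreducible surface $S^\circ\subset U_K$, and it satisfies (i). On $E$ the sections $s'_i$ and $s_i$ have the same zeros, which gives (ii).

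By (ii), $\Gamma$ has degree zero on the curves in $S-S^\circ$. If a curve $C\subset S$ meets $U_K$ then $\Gamma C\ge PC>0$. So $\Gamma|_S$ is nef, and on $S$ we have $\Gamma^2\ge\Gamma P\ge P^2>0$.
\end{proof}

\begin{rem}
So far the field $k$ has been arbitrary. By (iii) and the Hodge index theorem, the boundary of $S^\circ$ in a resolution of $S$ is negative definite. Thus a smooth pseudo-proper variety always contains a pseudo-proper surface through any finite set of points.
\end{rem}

\subsection{The main result}

\begin{theor}\label{mainth}
Let $U$ be a smooth quasi-projective variety of dimension $n\ge 2$ over $k=\Fbar$. The following conditions are equivalent.

(i) $U$ is pseudo-proper.

(ii) $U$ contains a smooth complete curve with ample normal bundle.

(iii) For every algebraically closed field $K\supset k$, every finite set $\Sigma\subset U(K)$ lies on a smooth complete curve $C\subset U_K$ with ample normal bundle.

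Moreover, assume that these conditions hold, and let $\pi\colon U\to X$ be a smooth morphism to a variety of dimension at least three that is injective on $\Sigma$. Then the curve in (iii) can be chosen so that $\pi|_C$ is a closed immersion.
\end{theor}
\begin{proof}
Clearly (iii) implies (ii), and (ii) implies (i) by Lemma \ref{jetlem}. Assume (i), and let $S^\circ\subset S$ be as in Proposition \ref{surfprop}.

The scheme $Z$ and the divisor $\Gamma$ are defined over $\Fbar$, so $\Gamma|_Z$ is torsion by \S\ref{keelsec}. The exceptional locus of $\Gamma|_S$ lies in $Z_K$, hence $\Gamma|_S$ is semiample by Keel's theorem. Let $g\colon S\to\oS$ be the associated morphism onto a projective surface, with $g_*\calO_S=\calO_\oS$. The set $S-S^\circ$ is the support of a Cartier divisor, and its components are exactly the curves contracted by $g$. By Zariski's main theorem, $g$ identifies $S^\circ$ with the complement of a finite subset of $\oS$.

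Let $C$ be a general hypersurface section of $\oS$ of large degree that passes through $\Sigma$. It misses that finite subset, and it is smooth and irreducible by Lemma \ref{bertlem}. Its normal bundle in $U_K$ is an extension of $\calO_C(lL)^{\oplus(n-2)}$ by an ample line bundle, so it is ample. This proves (iii).

For the last assertion, consider the subschemes of length two of $U_K$ that lie in a fiber of $\pi$. They form a family of dimension at most $2n-\dim X\le 2n-3$. Those meeting $\Sigma$ form a family of dimension at most $n-3$, and none of them is contained in $\Sigma$. The curve $C$ was obtained from $U_K$ by $n-1$ applications of Lemma \ref{bertlem}. By part (ii) of that lemma, for general choices $C$ contains none of these subschemes. Since $C$ is complete, $\pi|_C$ is a closed immersion.
\end{proof}

\section{Complete curves: numerical classes}\label{projsec}
In this section $X$ is a smooth projective variety of dimension at least two.

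\subsection{The torus bundle attached to a class}\label{torussec}
Assume that $\gamma\in N_1(X)_\bfQ$ satisfies (\ref{poseq}). Call a prime divisor $G$ {\em null} if $\gamma\cdot G=0$.

\begin{lem}\label{nulllem}
(i) If $D$ is pseudo-effective and $\gamma\cdot D=0$, then $D\equiv N_\sigma(D)$ and all components of $N_\sigma(D)$ are null.

(ii) The null prime divisors are linearly independent in $N^1(X)_\bfR$. In particular, there are finitely many of them.
\end{lem}
\begin{proof}
The class $\gamma$ is non-negative on the movable class $D-N_\sigma(D)$ and on each component of $N_\sigma(D)$. So it vanishes on all of them, and (i) follows from (\ref{poseq}). If $D$ is a finite sum of null prime divisors, then $D-N_\sigma(D)$ is effective by (Z1) and numerically trivial by (i). Thus $D=N_\sigma(D)$, and (Z2) gives (ii).
\end{proof}

Let $E_1,\dots,E_s$ be the null prime divisors and set $X_\gamma=X-\bigcup_jE_j$. Since $\gamma$ is rational, there are divisors $L_1,\dots,L_r$ such that $E_1,\dots,E_s,L_1,\dots,L_r$ is a basis of the hyperplane $\gamma^\perp\subset N^1(X)_\bfR$. For $u\in\bfR^r$ set $L_u=\sum u_iL_i$, and consider the torus bundle
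$$\pi\colon U_\gamma=\Spec_{X_\gamma}\Big(\bigoplus_{u\in\bfZ^r}\calO(L_u)\Big)\to X_\gamma.$$
The variety $U_\gamma$ is smooth and quasi-projective, and all $\calO(E_j)$ and $\calO(L_i)$ become trivial on it.

\begin{lem}\label{toruslem}
The variety $U_\gamma$ is pseudo-proper.
\end{lem}
\begin{proof}
Since $\pi$ is affine, it suffices to show that for each ample divisor $H$ on $X$ the space
$$H^0(U_\gamma,\pi^*H)=\bigoplus_{u\in\bfZ^r}H^0(X_\gamma,H+L_u)$$
is finite-dimensional. The divisor on $X$ of a non-zero element of the $u$-th summand has the form $D-F$. Here $D$ and $F$ are effective without common components, and $F$ is a combination of the $E_j$. It is enough to prove that only finitely many pairs $(u,F)$ occur.

If not, there is a sequence of such pairs whose norms $t$ tend to infinity and for which $(u,F)/t$ converges to some $(u_\infty,F_\infty)\ne 0$. The class of $\Delta=L_{u_\infty}+F_\infty$ is the limit of the classes of $D/t$. So $\Delta$ is pseudo-effective, and by (Z1) no component of $F_\infty$ occurs in $N_\sigma(\Delta)$. On the other hand, $\gamma\cdot\Delta=0$. By Lemma \ref{nulllem}(i) and the choice of the basis, $u_\infty=0$ and $F_\infty=N_\sigma(\Delta)$. Hence $F_\infty=0$ as well, a contradiction.
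\end{proof}

\subsection{Classes of curves with ample normal bundle}

\begin{theor}\label{classth}
Let $X$ be a smooth projective variety of dimension at least two over $k=\Fbar$, and let $\gamma\in N_1(X)_\bfQ$. Then a positive multiple of $\gamma$ is the class of a smooth curve with ample normal bundle if and only if $\gamma$ satisfies (\ref{poseq}).

In this case, for every algebraically closed field $K\supset k$, every finite set $\Sigma\subset X_\gamma(K)$ lies on a smooth curve in $X_K$ whose normal bundle is ample and whose class is a positive multiple of $\gamma$.
\end{theor}
\begin{proof}
Let $C\subset X$ be a smooth curve with ample normal bundle. By Lemma \ref{jetlem}, effective divisors have non-negative degree on $C$, and so do pseudo-effective classes. If $M$ is an $\bfR$-divisor with $M\cdot C=0$, then for any $H$ the degrees of $\lfloor mM\rfloor+H$ on $C$ are bounded. By the same lemma the numbers $h^0(X,\lfloor mM\rfloor+H)$ are bounded. In view of (Z3), the class of $C$ satisfies (\ref{poseq}).

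Conversely, let $\gamma$ satisfy (\ref{poseq}). Suppose first that $\dim X\ge 3$. Choose a point of $U_\gamma(K)$ over each point of $\Sigma$. By Lemma \ref{toruslem} and Theorem \ref{mainth}, these points lie on a smooth complete curve $C\subset(U_\gamma)_K$ that has ample normal bundle and is embedded by $\pi$. Since $\pi$ is smooth, the normal bundle of $\pi(C)$ is a quotient of that of $C$, and hence is ample. All $E_j$ and $L_i$ have degree zero on $\pi(C)$, so its class is proportional to $\gamma$. The factor is positive because both classes are positive on an ample divisor.

If $X$ is a surface then $\gamma$ is the class of a nef $\bfQ$-divisor. It is non-zero and movable, so $\gamma^2>0$. By \S\ref{keelsec} this divisor is semiample. The associated contraction identifies $X_\gamma$ with the complement of a finite set in a projective surface, and we conclude by Lemma \ref{bertlem}.
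\end{proof}

\begin{cor}\label{maincor}
Let $X$ be as in Theorem \ref{classth}.

(i) The cone $\Mov(X)$ is the closed convex cone generated by smooth curves with ample normal bundle. Every rational ray in its interior contains the class of such a curve.

(ii) Let $C\subset X$ be a smooth curve with ample normal bundle and let $q\ge 1$. Then there is a family of smooth irreducible curves, all numerically equivalent to the same positive rational multiple of $C$, such that $q$ general points of $X$ lie on one of its members.
\end{cor}
\begin{proof}
Let $\gamma$ satisfy (\ref{poseq}). Take for $K$ an algebraic closure of $k(X^q)$, and for $\Sigma$ the $q$ points given by the projections. The curve provided by Theorem \ref{classth} spreads out to a family of smooth irreducible curves over a variety that dominates $X^q$. For $\gamma=[C]$ this is (ii). In general it shows that $\gamma\in\Mov(X)$.

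Now $\Mov(X)$ lies in the dual of the pseudo-effective cone. Every rational class in the interior of this dual cone satisfies (\ref{poseq}), and such classes are dense in it. So the two cones coincide, and (i) follows from the theorem.
\end{proof}

\section{Proof of the key lemma}\label{keysec}
We return to an arbitrary $k$ and to the notation of \S\ref{notsec}. Fix $c$ as in Lemma \ref{polelem} and set $V=(1+ac)^nA^n$.

\subsection{Admissible divisors}

\begin{lem}\label{admlem}
Every admissible divisor $Q=A+\phi$ satisfies $0\le\phi\le cE$ and
$$1\le A^n\le A^{n-1}Q\le\dots\le Q^n\le V.$$
\end{lem}
\begin{proof}
For a sufficiently divisible $m$, the sheaf $\calO(mQ)$ is generated by its sections. They lie in $H^0(U,mA)=H^0(\oU,m(A+cE))$, so $\phi\le cE$. If $\Psi$ is a product of $n-1$ nef classes, it follows that $A\Psi\le Q\Psi\le(A+cE)\Psi\le(1+ac)A\Psi$. This gives the remaining inequalities.
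\end{proof}

The next lemma is a variant of the orthogonality estimate of \cite[\S4]{BDPP}, with the same proof.

\begin{lem}\label{ortholem}
For every $\eta>0$ there is an admissible $Q$ with $Q^{n-1}E<\eta$.
\end{lem}
\begin{proof}
Let $V_0\le V$ be the supremum of $Q^n$ over all admissible divisors. Take an admissible $Q$ and a rational $t\in(0,1]$. For a sufficiently divisible $m$, the base ideal of $|m(Q+tE)|$ contains $\calO(-mtE)$. Hence its normalized blow up is a model, and the moving part divided by $m$ is admissible. Fujita's theorem gives $\vol(Q+tE)\le V_0$.

Now apply Siu's inequality to $N_1=Q+taA$ and $N_2=t(aA-E)$. By Lemma \ref{admlem} the numbers $A^iQ^{n-i}$ lie in $[0,V]$, and the numbers $EA^iQ^{n-1-i}$ lie in $[0,aV]$. Expanding in $t$ we obtain
$$V_0\ge Q^n+ntQ^{n-1}E-c_1t^2,$$
where $c_1$ depends only on $n$, $a$ and $V$. Choose $t$ with $c_1t<\eta$, and then $Q$ with $V_0-Q^n<t\eta$. Then $nQ^{n-1}E<2\eta$.
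\end{proof}

\subsection{Truncation}
For an admissible $Q$ and an effective boundary divisor $F$ we set
$$x_i=FA^{n-1-i}Q^i\quad(0\le i\le n-1),\qquad y_i=F^2A^{n-2-i}Q^i\quad(0\le i\le n-2).$$
Note that $x_i\ge 0$. For a rational $s>0$ let $F_s=(F-sE)^+$, as in \S\ref{possec}.

If $F$ were bounded by a fixed multiple of $E$, then Lemma \ref{ortholem} would make $x_{n-1}$ small. We have no such bound, so we estimate the excess $F_s$, replacing one factor $A$ by $Q$ at a time. The argument is an intersection-theoretic analog of the comparison principle of Bedford and Taylor \cite{BT}.

\begin{lem}\label{trunclem}
Let $b=1+a(c+1)$ and $\Omega=A^{n-2-i}Q^i$, where $0\le i\le n-2$. Then
$$F_{(c+1)s}\,Q\,\Omega\ \le\ b\,F_s\,A\,\Omega+\frac{x_i^2-y_i}{4s}.$$
\end{lem}
\begin{proof}
Write $Q=A+\phi$ and set $D=F+s\phi-(c+1)sE$ and $H=D^+$. Since $0\le\phi\le cE$, we have
$$F_{(c+1)s}\le H\le F_s\le F.$$
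The supports of $D^+$ and $D^-$ are disjoint, so $H^2\Omega=HD\Omega$. This can be rewritten as
\begin{equation}\label{trunceq}
sH\phi\,\Omega=(H-\tfrac12F)^2\Omega-\tfrac14y_i+(c+1)sHE\Omega.
\end{equation}
From $0\le H\le F$ we get $|(H-\frac12F)A\Omega|\le\frac12x_i$. As $A^2\Omega\ge 1$, the Hodge index theorem gives $(H-\frac12F)^2\Omega\le\frac14x_i^2$. Also, $HE\Omega\le aHA\Omega$ because $aA-E$ is nef and $H$ is effective. Substituting in (\ref{trunceq}) we find that
$$HQ\Omega=HA\Omega+H\phi\,\Omega\le bHA\Omega+\frac{x_i^2-y_i}{4s}.$$
It remains to use $F_{(c+1)s}\le H$ on the left and $H\le F_s$ on the right.
\end{proof}

\begin{lem}\label{smalllem}
For every $R\ge 1$ there is $\eta>0$, independent of $Q$ and $F$, with the following property. If $Q^{n-1}E<\eta$, and if $x_i\le R$ and $y_i\ge -R$ for $0\le i\le n-2$, then $x_{n-1}<1$.
\end{lem}
\begin{proof}
Fix an integer $s\ge b^{n-1}(R^2+R)$ and set $u_i=F_{(c+1)^is}A^{n-1-i}Q^i$. By the projection formula, the intersection of a boundary divisor with $A^{n-1}$ involves only its coefficients along the prime components of $\oU-U$. Each of these components has $A$-degree at least one and occurs in $E$ with coefficient at least one. Since $x_0\le R\le s$, the corresponding coefficients of $F$ are at most $s$, and those of $F_s$ vanish. Thus $u_0=0$.

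By Lemma \ref{trunclem} we have $u_{i+1}\le bu_i+(R^2+R)/(4s)$. As $b\ge 2$, this gives
$$u_{n-1}\le\frac{b^{n-1}(R^2+R)}{4s}\le\frac14.$$
Let $m=(c+1)^{n-1}s$. Then $F\le F_m+mE$, so $x_{n-1}\le\frac14+mQ^{n-1}E$. We can take $\eta=1/(2m)$.
\end{proof}

\subsection{End of the proof}
It remains to derive the hypotheses of Lemma \ref{smalllem} from the single inequality $F^2P^{n-2}\ge 0$. This is the reason for adding $\delta A$ to $Q$.

\begin{proof}[Proof of Lemma \ref{keylem}]
Set $\delta=1/(8nV)$. In the first two steps, $Q$ is any admissible divisor, $P=Q+\delta A$, and $F$ is any effective boundary divisor.

Step 1. {\it For $0\le i\le n-2$ one has}
\begin{equation}\label{yeq}
y_i\le 2x_{i+1}^2-\frac{x_i^2}{2V}.
\end{equation}
Write $\langle D,D'\rangle=DD'A^{n-2-i}Q^i$, and set $v=\langle Q,Q\rangle$ and $v'=\langle A,Q\rangle$. By Lemma \ref{admlem}, $1\le v'\le v\le V$. The classes $F'=F-(x_{i+1}/v)Q$ and $A'=A-(v'/v)Q$ are orthogonal to $Q$, and
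$$-\langle F',F'\rangle\le x_{i+1}^2-y_i,\qquad -\langle A',A'\rangle\le V,\qquad\langle F',A'\rangle\ge x_i-x_{i+1}.$$
The form is negative semidefinite on $Q^\perp$, so the Cauchy--Schwarz inequality gives
$$x_i\le x_{i+1}+\sqrt{V(x_{i+1}^2-y_i)}.$$
Hence $x_i^2\le 2x_{i+1}^2+2V(x_{i+1}^2-y_i)$, which implies (\ref{yeq}).

Step 2. {\it If $F^2P^{n-2}\ge 0$, then $x_{n-1}$ controls all $x_i$ and $y_i$.} We have $F^2P^{n-2}=\sum_{i=0}^{n-2}w_iy_i$, where $w_i=\binom{n-2}{i}\delta^{n-2-i}$. Here $w_{n-2}=1$, and $2w_i\le 2n\delta w_{i+1}=w_{i+1}/(4V)$ for $i<n-2$. Summing (\ref{yeq}) with these weights gives
\begin{equation}\label{sumeq}
0\le\sum_{i=0}^{n-2}w_iy_i\le 2x_{n-1}^2-\frac1{4V}\sum_{i=0}^{n-2}w_ix_i^2.
\end{equation}
If $x_{n-1}=0$ then all $x_i$ vanish, and so $FP^{n-1}=0$.

If $x_{n-1}=1$ then $x_i^2\le 8V/w_i$ for $i\le n-2$. By (\ref{yeq}) the numbers $y_i$ are then bounded above, and by the first inequality in (\ref{sumeq}) they are bounded below as well. So there is $R\ge 1$, depending only on $n$ and $V$, such that $x_i\le R$ and $y_i\ge -R$ for $0\le i\le n-2$.

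Step 3. {\it Choice of $Q$.} Take $\eta$ for this $R$ as in Lemma \ref{smalllem}. By Lemma \ref{ortholem} there is an admissible $Q$ with $Q^{n-1}E<\eta$. Let $F$ be an effective boundary divisor with $F^2P^{n-2}\ge 0$. If $x_{n-1}\ne 0$, we can rescale $F$ so that $x_{n-1}=1$, and then Step 2 contradicts Lemma \ref{smalllem}. Therefore $x_{n-1}=0$, and $FP^{n-1}=0$ by Step 2.
\end{proof}

\section{Examples and discussion}\label{examsec}

\subsection{Examples}

\begin{exam}
Let $X$ be a smooth projective variety of dimension at least three over $\Fbar$. Let $L$ be a line bundle such that neither $L$ nor $L^{-1}$ is pseudo-effective. For any $H$ only finitely many of the bundles $H\otimes L^u$, $u\in\bfZ$, have sections. So the complement of the zero section in $L$ is pseudo-proper. By Theorem \ref{mainth}, every finite subset of $X(K)$ lies on a smooth curve on which $L$ is trivial. Since $K$ may be transcendental over $\Fbar$, such curves occur in families that cover a dense open subset of $X$.
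\end{exam}

\begin{exam}
Let $X$ be a normal proper variety of dimension at least two over $\Fbar$, not necessarily projective. Let $U\subset X$ be an open set whose complement has codimension at least two. Choose an alteration $\rho\colon Y\to X$ with $Y$ smooth and projective. For a line bundle $L$ on $Y$, the space $H^0(\rho^{-1}(U),L)$ embeds into $H^0(X,(\rho_*L)^{\vee\vee})$. Every line bundle on $\rho^{-1}(U)$ extends to $Y$, so $\rho^{-1}(U)$ is pseudo-proper. Taking images of curves, we see that any finite subset of $U(K)$ lies on a complete irreducible curve in $U_K$.
\end{exam}

\begin{exam}\label{cubicexam}
A classical example shows that the two theorems fail over $\bfC$. On a smooth plane cubic choose points $p_1,\dots,p_{10}$ that, together with $\calO(1)$, are linearly independent in the Picard group. Let $X$ be the blow up of the plane at these points, $E$ the strict transform of the cubic, and $H$ the class of a line. Since $E^2=-1$, the surface $X-E$ is pseudo-proper. It contains no complete curve, because $\Pic(X)\to\Pic(E)$ is injective. The nef and big class $\gamma=H+3E$ satisfies (\ref{poseq}). As $\gamma\cdot E=0$, no multiple of $\gamma$ is the class of an irreducible curve.
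\end{exam}

\subsection{Discussion}
In constructing curves we used the hypothesis $k=\Fbar$ only to pass from the numerical triviality of a divisor on $Z$ to its semiampleness on $S$. Example \ref{cubicexam} shows that over other fields this step meets a real obstruction. That example concerns a class on the boundary of the movable cone that contains no curve at all. It therefore does not rule out either part of Corollary \ref{maincor} over $\bfC$, and we do not know whether they hold there.

Hartshorne's conjecture for a curve $C$ asks for a family that has a multiple of $C$ as a member. Our surfaces depend only on the numerical class of $C$ and need not contain $C$. A proof of the full conjecture would have to use more of the neighborhood of $C$ than the finiteness in Lemma \ref{jetlem}.

\end{document}
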